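\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{para}[theorem]{}
\newtheorem{definition}[theorem]{Definition}
\newlist{mylist}{enumerate}{1}
\setlist[mylist]{label=(\alph*),noitemsep,topsep=0pt}

\newcommand{\g}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fS}{\mathfrak S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
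\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\BB}{\mathbb B}
\newcommand{\WW}{\mathbb W}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\sC}{\mathsf C}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\colim}{colim}

\title{Germ expansions and change of characteristic in affine Springer theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a sheaf-theoretic Shalika germ expansion on loop Lie algebras, in equal and in mixed characteristic. On the elements of depth greater than $r$, an equivariant sheaf of depth at most $r$ coincides with a unique object of the category generated by the generalized affine Springer sheaves. It is determined there by its restriction to the nilpotent locus. The same method shows that Witt vector affine Springer fibers have the same homology as their equal characteristic counterparts, compatibly with the affine Weyl group. This holds whenever $p$ does not divide the order of the Weyl group, and for every $p$ if $G=\GL_n$.
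\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\begin{para}{\bf Affine Springer sheaves.}
Let $\cO$ be a complete discrete valuation ring with uniformizer $\varpi$, fraction field $K$ of either characteristic, and algebraically closed residue field $\kappa$ of characteristic $p>0$. Let $G$ be a split connected reductive group with Lie algebra $\g$, Weyl group $W$ and extended affine Weyl group $\wt W$. Form the loop spaces $\cL G$ and $\cL\g$ from power series or from Witt vectors, and put $\fX=[\cL\g/\cL G]$.

The affine Grothendieck--Springer sheaf $\cS$ on $\fX$ has as its stalk at $\gamma$ the homology of the affine Springer fiber $\Fl_\gamma$. Its topologically nilpotent part is the affine Springer sheaf $\cS_{\rm tn}$. Bouthier, Kazhdan and Varshavsky \cite{BKV} proved that these sheaves are perverse on the regular semisimple locus when $K$ has characteristic $p$. Nissan and Varshavsky \cite{NV} proved this when $K$ has characteristic zero and $p$ exceeds twice the Coxeter number.

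These are the first members of a much larger family. Let $G_x$ be a parahoric subgroup, with Moy--Prasad lattices $\g_{x,s}$. Every constructible $G_x$-equivariant complex on $\g_{x,s}/\g_{x,r+}$ induces a sheaf on $\fX$, whose stalks are its geometric orbital integrals. Let $\cD_{\le r}$ be the thick subcategory generated by these sheaves, for all $x$ and all $s\le r$. We call its objects \emph{sheaves of depth at most $r$}. The Springer sheaves have depth zero. Sheaves modelled on general supercuspidal characters, as in \cite{BC,NY}, require positive depth.
\end{para}

\begin{para}{\bf Goal.}
We answer two questions. The first is how much of this family is governed by the Springer sheaves. The second is whether the Witt vector theory, which \cite{NV} develops in parallel with the power series theory, produces the same homology groups.

Let $\fX_{r+}\subset\fX$ be the closed substack of elements of depth greater than $r$. For $\GL_n$ this means that all eigenvalues have valuation greater than $r$. The intersection of the $\fX_{r+}$ is the nilpotent locus $\fN$. Let $\cU\subset\cD_{\le0}$ be the thick subcategory generated by the sheaves induced from the nilpotent cones of the reductive quotients of the $G_x$. It has finitely many generators, one of which is $\cS_{\rm tn}$. For $\GL_n$ it is generated by $\cS_{\rm tn}$ alone.
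\end{para}

\begin{theorem}\label{A}
Assume that $p$ is very good for $G$, or that $G=\GL_n$. Let $r\ge0$.
\begin{mylist}
\item The restriction functors $\cU\to\cD(\fX_{r+})$ and $\cU\to\cD(\fN)$ are fully faithful.
\item For every $\cK\in\cD_{\le r}$ there are an object $\cK^0\in\cU$ and an isomorphism $\cK|_{\fX_{r+}}\simeq\cK^0|_{\fX_{r+}}$. This pair is unique and functorial in $\cK$, and $\cK^0$ depends only on $\cK|_{\fN}$.
\end{mylist}
\end{theorem}

Thus the germs at $0$ of the sheaves of all depths form one category, namely $\cU$. On stalks, Theorem \ref{A} gives a germ expansion for homology groups (Corollary \ref{germs}). For $\GL_n$ it also shows that one invertible bimodule turns $H_*(\Fl_\gamma)$ into $H_*(\Fl_{\varpi\gamma})$, for all topologically nilpotent $\gamma$ at once.

Now let $K$ have characteristic zero and let $p\nmid|W|$. Put $m=2|W|$, let $T$ be a split maximal torus, and fix a generator $\sigma$ of the Galois group of $\cO[\varpi^{1/m}]$ over $\cO$. As in \cite{GKM} and \cite[\S7]{NV}, every regular semisimple conjugacy class with integral invariants is represented in
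\[
\ft_w(\cO)=\{\gamma\in\ft(\cO[\varpi^{1/m}])\mid\sigma\gamma=w\gamma\}
\]
for some $w\in W$. We say that regular elements $\gamma\in\ft_w(\cO)$ and $\gamma^\flat\in\ft_w(\kappa[[t]])$ \emph{match} if, for every root $\alpha$, the elements $d\alpha(\gamma)$ and $d\alpha(\gamma^\flat)$ have the same valuation and the same leading coefficient.

\begin{theorem}\label{B}
\begin{mylist}
\item Assume that $p\nmid|W|$. Every regular $\gamma\in\ft_w(\cO)$ has a matching $\gamma^\flat$, and for every matching pair there is an isomorphism
\[
H_*(\Fl_\gamma,\overline{\mathbb Q}_\ell)\simeq H_*(\Fl_{\gamma^\flat},\overline{\mathbb Q}_\ell).
\]
It commutes with Lusztig's action of $\wt W$ and with the action of the component group of the loop group of the centralizer.
\item Let $G=\GL_n$ and let $p$ be arbitrary. For every regular semisimple $\gamma\in\mathfrak{gl}_n(\cO)$ there are an element $\gamma^\flat\in\mathfrak{gl}_n(\kappa[[t]])$ with squarefree characteristic polynomial and a $\wt W$-equivariant isomorphism $H_*(\Fl_\gamma,\overline{\mathbb Q}_\ell)\simeq H_*(\Fl_{\gamma^\flat},\overline{\mathbb Q}_\ell)$.
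\end{mylist}
\end{theorem}

The condition on $p$ involves neither $\gamma$ nor the ramification of $K$, and part (b) includes wildly ramified elements. By part (a), statements about these modules which have been proved by global methods, such as the theorem of Yun \cite{Yun}, pass to mixed characteristic for the same tame primes.

\begin{para}{\bf Relation to earlier work.}
\begin{mylist}
\item For functions, Theorem \ref{A} corresponds to the germ expansion of Shalika \cite{Sh} and the finiteness theorem of Howe \cite{Ho}, in the sharp range found by Waldspurger \cite{Wa1} and DeBacker \cite{DeB}. Proposition \ref{descent} is DeBacker's ``descent and recovery'' carried out for sheaves. The uniqueness of $\cK^0$ and the full faithfulness concern morphisms, which functions do not see. They come from Proposition \ref{orth}, which combines a Mackey filtration with Braden's theorem.
\item Depth zero character sheaves on loop groups are studied by He, Heleodoro and Zhu \cite{HHZ}. Our functors $\ind_{\mu,n}$ are the spiral inductions of Lusztig and Yun \cite{LY}. Lattices of varying slope also appear in the work of Yang \cite{Ya} and in Webster's wall-crossing functors for Coulomb branches \cite{We}. The passage from $\gamma$ to $t\gamma$ is related to Coulomb branches in \cite{GKO}.
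\item Orbital integrals were compared between the two characteristics by Waldspurger \cite{Wa2}, and the dimension of Witt vector affine Springer fibers was found by Chi \cite{Chi}. Bartling and Ito \cite{BI} identify the fibers themselves, modulo a lattice, when $K$ is sufficiently ramified in terms of $\gamma$. We use Bando's family of rings \cite{Ba}, from which \cite{NV} deduces flatness of the Chevalley map. We show that homology is constant in this family. The induction on Levi subgroups follows ideas of \cite{Wa2} and Tsai \cite{Ts}. For $\GL_n$, compare the recursion of Kivinen and Tsai \cite{KT} in the tame case.
\end{mylist}
\end{para}

\begin{para}{\bf What is not proved.}
We make no claim about perversity in positive depth. We also do not prove that $H_*(\Fl_\gamma)$ is independent of the leading coefficients of the $d\alpha(\gamma)$. The element $\gamma^\flat$ in Theorem \ref{B}(b) has a reduced spectral curve, but it may be inseparable over $\kappa((t))$.
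\end{para}

\begin{para}{\bf Organization of the paper.}
\begin{mylist}
\item Section \ref{s:loops} sets up Moy--Prasad filtrations over a field and over Bando's line. Section \ref{s:graded} contains the finite-dimensional input.
\item Section \ref{s:depth} reduces sheaves of depth at most $r$ to sheaves on graded pieces. Section \ref{s:cross} compares the resulting categories for different $r$.
\item Section \ref{s:families} proves that geometric orbital integrals are constant in suitable families.
\item Section \ref{s:main} deduces Theorems \ref{A} and \ref{B}(a). Appendix \ref{s:wild} proves Theorem \ref{B}(b).
\end{mylist}
\end{para}

\section{Loop groups and their filtrations}\label{s:loops}

\begin{para}{\bf Sheaves.}
We use the categories $\cD(-)$ of ind-constructible $\overline{\mathbb Q}_\ell$-sheaves on perfect stacks, for $\ell\ne p$; see \cite[\S5]{BKV} and \cite[\S10]{NV}. Varieties are replaced by their perfections, and pfp means perfectly finitely presented.
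\begin{mylist}
\item Restriction and pullback mean $!$-pullback unless a star is shown. The functor $\cD$ satisfies descent and takes cofiltered limits of affine schemes to colimits. We write $\cD_c$ for bounded constructible objects and $\Hom$ for the complex of morphisms.
\item We have functors $j_*$ for pfp locally closed embeddings, and left adjoints $f_!$ to $f^!$ for ind-pfp-proper maps. Both commute with arbitrary pullback. A closed embedding $i$ with complement $j$ gives a triangle $i_*i^!\to\mathrm{id}\to j_*j^!$.
\item A subcategory is \emph{thick} if it is closed under shifts, cones and retracts. Generation is always meant in this sense.
\end{mylist}
\end{para}

\begin{para}\label{bases}{\bf The two bases.}
Let $\WW$ be the ring of Witt vectors of $\kappa$. Fix $m$ prime to $p$ and a primitive $m$-th root of unity $\zeta\in\WW$. We consider two pairs $(S,\BB)$, where $\BB$ is a functor on perfect $S$-algebras $R$.
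\begin{mylist}
\item $S=\Spec\kappa$ and $\BB(R)=W_\cO(R)[u]/(u^m-\varpi)$. Here $W_\cO(R)$ is the ring of $\cO$-Witt vectors, or $R[[\varpi]]$ in equal characteristic.
\item $K$ has characteristic zero, $S$ is the affine line with coordinate $\xi$, and
\[
\BB(R)=W_\cO(R)[[u]]/(\varpi-[\xi]^mu^m).
\]
This is a chart of Bando's family for the ring $\cO[\varpi^{1/m}]$; see \cite{Ba} or \cite[Appendix A]{NV}. Its fibers at $\xi=1$ and $\xi=0$ are the rings in (a) for $\cO$ and for $\kappa[[t]]$.
\end{mylist}
In both cases $\BB(R)$ is a $u$-torsion free, $u$-complete $\WW[u]$-algebra with $\BB(R)/u=R$. It has an automorphism $\sigma$ with $\sigma(u)=\zeta u$. We put $t=u^m$ and give $t$ valuation $1$.
\end{para}

\begin{para}\label{MP}{\bf Moy--Prasad filtrations.}
Let $G$ be split connected reductive over $\WW$, with an automorphism $\theta$ such that $\theta^m=1$. We always assume that $p$ is very good for $G$, or that $G$ is a general linear group and $\theta=1$. Put
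\[
\cL G(R)=\{g\in G(\BB(R)[1/u])\mid\sigma(g)=\theta(g)\},
\]
and define $\cL\g$ likewise. The case $\theta\ne1$ is needed only for Theorem \ref{B}(a).
\begin{mylist}
\item Let $A$ be a maximal torus of $(G^\theta)^0$, and let $\cA=X_*(A)\otimes\RR$. An \emph{affine weight} is a pair $a=(\alpha,j)\in X^*(A)\times\ZZ$ such that the summand $\g_a\subset\g$, on which $A$ acts by $\alpha$ and $\theta$ by $\zeta^j$, is nonzero. Put $a(x)=\alpha(x)+j/m$ for $x\in\cA$.
\item The lattice $\g_{x,s}\subset\cL\g$ is topologically spanned by the $u^j\g_a$ with $a(x)\ge s$, and $\g_{x,s+}$ by those with $a(x)>s$. Their quotient is the base change to $S$ of
\[
V_{x,s}=\bigoplus_{a(x)=s}\g_a\otimes\kappa\ \subset\ \g_\kappa .
\]
These spaces form an $\RR/\ZZ$-grading of $\g_\kappa$, given by a diagonalizable subgroup scheme $\Delta_x\subset A_\kappa\times\ZZ/m$. The reductive group $L_x=(G_\kappa^{\Delta_x})^0$ acts on $V_{x,s}$ and has $A_\kappa$ as a maximal torus.
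\item We have subgroups $G_x\supset G_{x,s}\supset G_{x,s+}$ of $\cL G$, for $s>0$, and $G_{x,0+}$. For the split group over $\BB$ they are built from root subgroups and congruence subgroups of the torus $Z_G(A)$. One then takes fixed points of $\theta^{-1}\sigma$, and for $G_x$ the identity component. Taking fixed points is exact on the graded pieces, because $p\nmid m$. So the Chevalley relations give the usual formulas over either base:
\[
G_x/G_{x,0+}=L_x,\qquad G_{x,s}/G_{x,s+}=V_{x,s}\quad(s>0),
\]
\begin{equation}\label{comm}
\Ad(h)X\equiv X+[\bar h,\bar X]\pmod{\g_{x,(s+s')+}}\qquad(h\in G_{x,s'},\ X\in\g_{x,s},\ s'>0).
\end{equation}
Bars denote images in the graded pieces. Over a geometric point of $S$ these are the parahoric and Moy--Prasad subgroups of a tamely ramified group \cite{KP}.
\item For $\theta=1$, the quotient $\cL G/G_x$ is an ind-pfp-proper ind-algebraic space over $S$ \cite{Zh,Ba}. For general $\theta$ we only need it to be ind-pfp. This holds because $\cL G/G_{x,0+}$ is the fixed locus of $\theta^{-1}\sigma$ on the corresponding quotient for the split group over $\BB$. Indeed, $H^1(\ZZ/m,-)$ vanishes on pro-unipotent groups.
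\end{mylist}
\end{para}

\begin{para}\label{depth}{\bf Depth of an element.}
Let $f\in\WW[\g]^G$ be homogeneous of degree $k>0$, and let $X\in\g_{x,s}$. Every monomial of $f$ has $A$-weight zero. Hence $f(X)$ has valuation at least $ks$, and its coefficient of $t^{ks}$ is $f(\bar X)$.

We say that $X\in\cL\g$ has \emph{depth greater than $r$} if $f(X)$ has valuation greater than $kr$ for all such $f$. This is a pfp-closed condition. An element $X\in\g_{x,s}$ has depth greater than $s$ if and only if $\bar X$ lies in the nilpotent cone $\cN\subset V_{x,s}$.
\end{para}

\begin{para}\label{cells}{\bf Cells.}
\begin{mylist}
\item The equations $a(x)=0$ and $a(x)=s$ cut $\cA\times\RR$ into relatively open rational polyhedra, which we call \emph{cells}. There are finitely many cells modulo $X_*(A)\times\ZZ$. The values of the \emph{height} $s$ on a cell form a point or a bounded open interval. We call these points, and the endpoints of these intervals, \emph{critical}. They form a set of rational numbers which is finite modulo $\ZZ$.
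\item Write $(x,s)\preceq(y,s')$ if $(x,s)$ lies in the closure of the cell of $(y,s')$. Suppose that $s'$ is not critical and that no critical height lies strictly between $s$ and $s'$. Then for every $y$ there is an $x$ with $(x,s)\preceq(y,s')$.
\item Let $(x,s)\preceq(y,s')$, and put $\mu=y-x$, $n=s'-s$, $V=V_{x,s}$ and $L=L_x$. Write $V(i)$, $V(\ge i)$ and so on for the sums of weight spaces of $\mu$. Let $P\subset L$ be the parabolic subgroup of $\mu$, with Levi subgroup $L(0)$. Then $G_y$, $\g_{y,s'}$ and $\g_{y,s'+}$ are the preimages of $P$, $V(\ge n)$ and $V(>n)$. In particular $L_y=L(0)$ and $V_{y,s'}=V(n)$.
\item Pullback and proper pushforward along
\[
[V(n)/L(0)]\longleftarrow[V(\ge n)/P]\longrightarrow[V/L]
\]
define a functor $\ind_{\mu,n}\colon\cD_c([V_{y,s'}/L_y])\to\cD_c([V_{x,s}/L_x])$. It is defined over $\kappa$ and involves neither $S$ nor $\BB$.
\end{mylist}
\end{para}

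\section{Nilpotent orbits in graded Lie algebras}\label{s:graded}

In this section everything is over $\kappa$. We write $V=V_{x,s}$ and $L=L_x$, and $\chi$ is the adjoint quotient map of $\g$.

\begin{lemma}\label{cochar}
\begin{mylist}
\item Each fiber of $\chi$ meets $V$ in finitely many $L$-orbits.
\item For every $e\in\cN$ there is a cocharacter $\lambda$ of $L$, with parabolic subgroup $P$, such that $e\in V(2)$, $Z_L(e)\subset P$, and
\[
[e,V_{x,s'}(i-2)]=V_{x,s+s'}(i)\qquad\text{for all }s'\in\RR\text{ and }i\ge1.
\]
\end{mylist}
\end{lemma}

\begin{proof}
(a) Centralizers in $G$ of elements of $\g$ are smooth \cite[Theorem 1.2]{BMRT}. So the tangent space of $Gv\cap V$ at $v$ lies in $[\g,v]\cap V=[\Lie L,v]$. Hence every $L$-orbit in $Gv\cap V$ is open. A fiber of $\chi$ contains finitely many $G$-orbits.

(b) By \cite[\S5]{Ja}, the cocharacters $\lambda$ of $G$ associated to $e$ have the three stated properties for the trivial grading. They depend only on the line $\kappa e$, and the unipotent radical $R$ of $Z_G(e)$ permutes them simply transitively. So the stabilizer $N$ of this line in $G\rtimes\ZZ/m$ is the smooth group $R\rtimes Z_N(\lambda)$.

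The image of $\Delta_x$ lies in $N$. Two splittings of an extension of a diagonalizable group scheme by a smooth connected unipotent group are conjugate \cite[XVII, 5.1.1]{SGA3}. Hence the image of $\Delta_x$ is $R(\kappa)$-conjugate into $Z_N(\lambda)$. So some associated cocharacter is fixed by $\Delta_x$, and it lies in $L$. It remains to take weight spaces of $\Delta_x$.
\end{proof}

After moving $e$ in its orbit, we may and do assume that $\lambda\in X_*(A)$. Write $P=L(0)U$, and let $P^-=L(0)U^-$ be the opposite parabolic subgroup.

\begin{lemma}\label{orbits}
\begin{mylist}
\item The orbit $L(0)e$ is open in $V(2)$, and $Pe=L(0)e+V(>2)$. We have $[Le/L]=[Pe/P]$, and pullback $\cD_c([L(0)e/L(0)])\to\cD_c([Le/L])$ is an equivalence.
\item A nilpotent orbit which meets $e+V(<2)$ contains $e$ in its closure. Moreover $Le\cap(e+V(<2))=U^-e$.
\end{mylist}
\end{lemma}

\begin{proof}
(a) By Lemma \ref{cochar}(b), the orbits $L(0)e\subset V(2)$ and $Ue\subset e+V(>2)$ are open. The second is also closed, since $U$ is unipotent. We have $Z_L(e)=Z_P(e)=Z_{L(0)}(e)\ltimes Z_U(e)$. The unipotent group $Z_U(e)$ is contracted by $\lambda$, so it is connected. This gives the remaining assertions.

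(b) The action $a\mapsto a^2\lambda(a^{-1})$ of $\mathbb G_m$ contracts $e+V(<2)$ to $e$. It preserves every nilpotent orbit, because these orbits are conic by Lemma \ref{cochar}(b). This proves the first assertion.

The map $Le\to L/P$, $ge\mapsto gP$, is invariant under scaling. If $v=ge$ lies in $e+V(<2)$, then $\lambda(a^{-1})gP$ therefore tends to $P$ as $a\to0$. So we can write $g=u^-q$ with $u^-\in U^-$ and $q\in P$. Then $qe$ lies in $V(\ge2)\cap(e+V(<2))=\{e\}$, and $v=u^-e$.
\end{proof}

\begin{corollary}\label{updown}
\begin{mylist}
\item The objects of $\cD_c([V/L])$ supported on $\cN$ are generated by objects of the form $\ind_{\lambda,2}(F')$, where $e$ runs over representatives of the nilpotent orbits.
\item The category $\cD_c([\cN/L])$ is generated by restrictions to $\cN$ of objects of the form $\ind_{-\lambda,-2}(F')$.
\end{mylist}
\end{corollary}

\begin{proof}
In both parts the category is generated by the objects $j_*E$, where $j$ is the embedding of a nilpotent orbit $Le$ and $E\in\cD_c([Le/L])$. By Lemma \ref{orbits}(a), $E$ is the pullback of an object $E_0$ on the open orbit $L(0)e\subset V(2)$. Let $F'$ be the $*$-extension of $E_0$ to $V(2)$. Then $j_*E\simeq\ind_{\lambda,2}(F')$, which proves (a).

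The object $\ind_{-\lambda,-2}(F')$ is the $*$-pushforward of the pullback of $E_0$ along
\[
[(L(0)e+V(<2))/P^-]\to[V/L].
\]
By Lemma \ref{orbits}(b), its restriction to a nilpotent orbit vanishes unless the closure of that orbit contains $e$. Over $Le$ this map is $BZ_{L(0)}(e)\to BZ_L(e)$, whose fibers are affine spaces. So the restriction to $Le$ is a shift of $E$. Part (b) follows by descending induction on the dimension of the orbit.
\end{proof}

\begin{lemma}\label{braden}
Let $F\in\cD_c([V/L])$ be equivariant for some positive power of the scaling action, and let $F|_\cN=0$. Let $\mu\in X_*(A)$, let $n$ be a positive integer, and let $\pi\colon V(\ge-n)\to V(-n)$ be the projection. Then $\pi_!$ of the $*$-restriction of $F$ to $V(\ge-n)$ is zero.
\end{lemma}

\begin{proof}
The object $F$ is equivariant for a power of the action $a\mapsto a^n\mu(a)$. The fixed, attracting and repelling loci of this action are $V(-n)$, $V(\ge-n)$ and $V(\le-n)$. Braden's theorem \cite{Br} identifies the complex in question with the $*$-pushforward to $V(-n)$ of the $!$-restriction of $F$ to $V(\le-n)$. This restriction is zero, since $V(\le-n)\subset\cN$.
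\end{proof}

The next statement is used for both parts of Theorem \ref{B}.

\begin{proposition}\label{raise}
Let $r\le d$. Suppose we are given exact functors $\Phi_{x,s}$ from $\cD_c([V_{x,s}/L_x])$ to a stable category, for all $x\in\cA$ and $s\in[r,d]$, with the following properties.
\begin{mylist}
\item If $(x,s)\preceq(y,s')$, then $\Phi_{y,s'}\simeq\Phi_{x,s}\circ\ind_{y-x,s'-s}$.
\item If $s<d$ and $F|_\cN=0$, then $\Phi_{x,s}(F)=0$.
\end{mylist}
Then the image of each $\Phi_{x,r}$ lies in the thick subcategory generated by the images of the $\Phi_{y,d}$.
\end{proposition}

\begin{proof}
Let $s<d$. Let $s_1$ be the least number greater than $s$ which is critical or equal to $d$. It suffices to show that the image of $\Phi_{x,s}$ is generated by the images of functors $\Phi_{x_1,s_1}$, because $d$ is then reached in finitely many steps.

By (b) and Corollary \ref{updown}(a), it is enough to consider $F=\ind_{\lambda,2}(F')$. For small $\epsilon>0$, put $(y,s')=(x+\epsilon\lambda,s+2\epsilon)$. Then $(x,s)\preceq(y,s')$ and $\Phi_{x,s}(F)\simeq\Phi_{y,s'}(F')$. By \ref{cells}(b) there is a point $(x_1,s_1)\preceq(y,s')$, and we apply (a) again.
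\end{proof}

\section{Sheaves of bounded depth}\label{s:depth}

In this section and the next, $S=\Spec\kappa$, $m=1$ and $\theta=1$.

\begin{definition}
\begin{mylist}
\item A \emph{test sheaf of depth at most $r$ at $(x,s)$}, where $s\le r$, is an object $\cF$ on $[\g_{x,s}/G_x]$ which is pulled back from a constructible object on $[(\g_{x,s}/\g_{x,r+})/G_x]$. The map $p_x\colon[\g_{x,s}/G_x]\to\fX$ is ind-pfp-proper, and we put $\Ind(\cF)=p_{x!}\cF$. These objects generate $\cD_{\le r}$.
\item For $s=r$ we get functors $\Ind_{x,r}\colon\cD_c([V_{x,r}/L_x])\to\cD(\fX)$. By \ref{cells}(c) and base change, they satisfy condition (a) of Proposition \ref{raise}.
\item Let $\cC_r$ be generated by all the $\Ind_{x,r}(F)$, and let $\cC_{r+}$ be generated by those with $F$ supported on $\cN$. Thus $\cU=\cC_{0+}$.
\item Let $\Gamma_{r+}=\iota_*\iota^!$, where $\iota$ is the embedding $\fX_{r+}\to\fX$. By \ref{depth} and base change,
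\[
\Gamma_{r+}\Ind_{x,r}(F)\simeq\Ind_{x,r}(i_*i^!F),
\]
where $i$ is the embedding of $\cN$.
\end{mylist}
\end{definition}

\begin{proposition}\label{descent}
We have $\Gamma_{r+}(\cD_{\le r})\subset\cC_{r+}$.
\end{proposition}

\begin{proof}
Refine the cells by adding the equations $a(x)=r$ and $s=r$. The new critical heights still form a discrete set, and \ref{cells}(b),(c) remain valid. Let $\cF$ be a test sheaf at $(x,s)$. We use induction on the number of critical heights in $(s,r]$. The case $s=r$ is clear, so let $s<r$.

Elements of $\g_{x,s}$ whose image in $V_{x,s}$ is not nilpotent do not lie in $\fX_{r+}$. So we may assume that $\cF$ is the $*$-extension of an object $\cF_Z$ on the preimage of one nilpotent orbit $L_xe$. Put $(y,s')=(x+\epsilon\lambda,s+2\epsilon)$ for small $\epsilon>0$. By Lemma \ref{orbits}(a), the quotient of this preimage by $G_x$ is $[Z/G_y]$, where $Z$ is the preimage of $Pe$. The set $Z$ is open in $\g_{y,s'}$ and stable under translation by $\g_{y,s'+}$. Hence $\Ind(\cF)\simeq\Ind(\cF')$, where $\cF'$ is the $*$-extension of $\cF_Z$ to $[\g_{y,s'}/G_y]$.

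We claim that $\cF'$ is a test sheaf of depth at most $r$. The lattice $\g_{y,r+}$ is the preimage of $V_{x,r}(>0)$ in $\g_{x,r}$. So the fibers of the affine bundle
\[
\rho\colon Z/\g_{x,r+}\to Z/\g_{y,r+}
\]
are the sets $X+V_{x,r}(>0)$. By \eqref{comm}, the subgroup $G_{x,r-s}\subset G_y$ acts on $Z/\g_{x,r+}$ through the vector group $V_{x,r-s}$. The orbit of $X$ is $X+[V_{x,r-s},\bar X]$, and its stabilizer is connected. Since $\bar X\in Pe$, Lemma \ref{cochar}(b) shows that this orbit contains the fiber of $\rho$ through $X$. So $\cF_Z$ is constant on the fibers of $\rho$. Therefore $\cF_Z\to\rho^!\rho_!\cF_Z$ is an isomorphism, and the claim follows by base change.

Let $s_1\le r$ be the least critical height greater than $s$, and choose $(x_1,s_1)\preceq(y,s')$. Then $G_y\subset G_{x_1}$, $\g_{y,s'}\subset\g_{x_1,s_1}$ and $\g_{x_1,r+}\subset\g_{y,r+}$. So the proper pushforward of $\cF'$ to $[\g_{x_1,s_1}/G_{x_1}]$ is a test sheaf of depth at most $r$ which induces the same sheaf on $\fX$. The induction hypothesis applies to it.
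\end{proof}

From now on, cells and critical heights are again those of \ref{cells}.

\begin{lemma}\label{between}
If $r<r'$ and $(r,r']$ contains no critical height, then $\cC_{r+}=\cC_{r'}=\cC_{r'+}$.
\end{lemma}

\begin{proof}
For every $y$ there is a point $(x,r)\preceq(y,r')$. Since $n=r'-r$ is positive, $V_{x,r}(\ge n)$ consists of nilpotent elements, and so does $V_{y,r'}=V_{x,r}(n)$. Hence $\cC_{r'+}=\cC_{r'}\subset\cC_{r+}$.

By Corollary \ref{updown}(a), the category $\cC_{r+}$ is generated by objects $\Ind_{y,r+2\epsilon}(F')$. These lie in $\cC_{r'}$ by \ref{cells}(b).
\end{proof}

\section{Crossing a critical depth}\label{s:cross}

\begin{para}\label{equiv}{\bf Forgetting equivariance.}
Let $Z$ be a $G_x$-stable closed subscheme of a lattice, and let $\cF,\cG\in\cD([Z/G_x])$ with $\cF|_Z$ compact. Descent and the K\"unneth formula show that $\Hom_Z(\cF,\cG)$ is a module over the chain algebra $C_*(L_x)$, and that $\Hom_{[Z/G_x]}(\cF,\cG)$ is its complex of derived invariants.

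As $L_x$ is connected, $C_*(L_x)$ is a finite extension of shifts of the trivial module. So taking derived invariants is conservative. Thus a natural map between two such $\Hom$ complexes is an isomorphism equivariantly if and only if it is so non-equivariantly.
\end{para}

\begin{proposition}\label{orth}
Let $(x,d)$ and $(y,r)$ be rational points with $r<d$. Let $F\in\cD_c([V_{x,d}/L_x])$ be as in Lemma \ref{braden}, and let $F'\in\cD_c([V_{y,r}/L_y])$ be arbitrary. Then
\[
\Hom(\Ind_{x,d}F,\Ind_{y,r}F')=0 .
\]
\end{proposition}

\begin{proof}
Let $\cF$ be the pullback of $F$ to $\g_{x,d}$. By adjunction and \ref{equiv}, it suffices to show that $\Hom_{\g_{x,d}}(\cF,p_x^!\Ind_{y,r}F')=0$.

By base change, $p_x^!\Ind_{y,r}F'$ is the pushforward to $\g_{x,d}$ of the pullback of $F'$ to
\[
\{(X,gG_y)\in\g_{x,d}\times\cL G/G_y\mid X\in\Ad(g)\g_{y,r}\}.
\]
Filter $\cL G/G_y$ by closed finite unions of $G_x$-orbits. Since $\cF$ is compact, it suffices to treat the $*$-pushforward from the part $Z_C$ lying over one orbit $C$. This orbit contains a point of the normalizer of $A$. After moving $y$ by that point, we may assume that $C=G_x/(G_x\cap G_y)$. Then
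\[
Z_C=G_x\times^{G_x\cap G_y}E,\qquad E=\g_{x,d}\cap\g_{y,r}.
\]

Dividing by $\g_{x,N}$ for large $N$ makes all these spaces finite-dimensional. By adjunction, we must show that $\mathcal Hom$ from the $*$-pullback of $F$ to the $!$-pullback of $F'$ has no cohomology on $Z_C$. Its $*$-pushforward to $C$ is $G_x$-equivariant, so it suffices to show that the $!$-fiber at the base point vanishes. Up to a shift, this fiber is $\Hom_E(q^*F,q'^!F')$, where $q$ and $q'$ are the projections of $E$ to $V=V_{x,d}$ and to $V_{y,r}$.

Let $(\mu,n)$ be a positive integral multiple of $(y-x,d-r)$. The lattice $E$ is spanned by the affine weights with $a(x)\ge d$ and $a(y)\ge r$. Hence $q(E)=V(\ge-n)$. The space $E'=q'(E)$ has $V(-n)$ as a quotient, namely the span of the weights with $a(x)=d$ and $a(y)=r$. The map
\[
(q,q')\colon E\to V(\ge-n)\times_{V(-n)}E'
\]
is a surjective homomorphism with connected unipotent kernel. By base change, $q'_!q^*F$ is therefore a shift of the pullback to $E'$ of the complex in Lemma \ref{braden}. That complex is zero. So $\Hom_E(q^*F,q'^!F')=\Hom(q'_!q^*F,F')=0$.
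\end{proof}

\begin{proposition}\label{cross}
Let $d$ be critical, and let $r<d$ be a rational number such that $[r,d)$ contains no critical height. Then $\Gamma_{d+}$ induces an equivalence $\cC_r\to\cC_{d+}$.
\end{proposition}

\begin{proof}
The category $\cC_r$ is generated by the objects $\cK=\Ind_{y,r}(F')$ with $y$ rational. Choose a rational point $(x,d)\preceq(y,r)$. Then $\cK\simeq\Ind_{x,d}(F)$, where $F=\ind_{\mu,-n}(F')$ for some $\mu\in X_*(A)$ and some integer $n>0$. In particular $\Gamma_{d+}\cK\in\cC_{d+}$.

The cocharacter $\mu$ is central in $L_y$ and acts on $V_{y,r}$ with weight $-n$. So $F'$, and hence $F$, is equivariant for the $n$-th power of the scaling action. The cone of $\Gamma_{d+}\cK\to\cK$ is $\Ind_{x,d}(j_*j^!F)$, where $j$ is the embedding of the complement of $\cN$. The object $j_*j^!F$ satisfies the hypotheses of Lemma \ref{braden}. By Proposition \ref{orth}, the cone has no morphisms to any $\cK'\in\cC_r$. Therefore
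\[
\Hom(\cK,\cK')\simeq\Hom(\Gamma_{d+}\cK,\cK')\simeq\Hom(\Gamma_{d+}\cK,\Gamma_{d+}\cK').
\]
Thus $\Gamma_{d+}$ is fully faithful on $\cC_r$, and its essential image is thick.

For small $\epsilon>0$ we have $\Ind_{x,d}\circ\ind_{-\lambda,-2}\simeq\Ind_{x-\epsilon\lambda,d-2\epsilon}$. This functor takes values in $\cC_r$ by \ref{cells}(b). By Corollary \ref{updown}(b), the images of its values under $\Gamma_{d+}$ generate $\cC_{d+}$.
\end{proof}

\section{Families with constant leading terms}\label{s:families}

In this section $(S,\BB)$ is Bando's line \ref{bases}(b), $\theta$ is arbitrary, and $p\nmid|W|$.

\begin{para}\label{const}{\bf Constant complexes.}
\begin{mylist}
\item Pullback $\cD(\Spec\kappa)\to\cD(S)$ is fully faithful and preserves colimits. We call the objects of its image \emph{constant}. They form a thick subcategory closed under direct sums. The fibers of a constant object at $\xi=0$ and $\xi=1$ are canonically isomorphic, compatibly with all endomorphisms of that object.
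\item Let $Y=\colim Y_i$ be ind-pfp over $S$, with closed transition maps and structure maps $f_i$. For a sheaf $F$ on $Y$, put $\sC(Y,F)=\colim f_{i*}(F|_{Y_i})$. This commutes with base change on $S$. If $Y$ is ind-proper, the fibers of $\sC(Y,\omega)$ compute the homology of the fibers of $Y$.
\item For $\gamma\in\cL\g(S)$, put
\[
Y_{x,s}=\{g\in\cL G/G_x\mid\Ad(g^{-1})\gamma\in\g_{x,s}\}.
\]
It maps to $[V_{x,s}/L_x]$, and pulling back $F$ along this map we define $\Phi_{x,s}(F)=\sC(Y_{x,s},F)$. By \ref{cells}(c), these functors satisfy condition (a) of Proposition \ref{raise}.
\end{mylist}
\end{para}

\begin{definition}
Let $T\subset G$ be a $\theta$-stable maximal torus. An element $\gamma\in\cL\ft(S)$ is \emph{steady of level $r$} if the following conditions hold.
\begin{mylist}
\item For every root $\alpha$ we have $d\alpha(\gamma)\in u^{n_\alpha}([c_\alpha]+u\BB)$, with $n_\alpha\in\ZZ$ and $c_\alpha\in\kappa^\times$.
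\item The valuation of $\gamma$ is at least $r$, and its coefficient of $t^r$ lies in $\ft(\kappa)$, so it does not depend on $\xi$.
\end{mylist}
\end{definition}

\begin{theorem}\label{steady}
If $\gamma$ is steady of level $r$, then $\Phi_{x,r}(F)$ is constant for all $x\in\cA$ and $F\in\cD_c([V_{x,r}/L_x])$.
\end{theorem}

\begin{proof}
We use induction on the number of roots.

\emph{Step 1: tori.} If $G=T$, then $\cL G$ is a disjoint union of translates of $G_x$ by elements $u^\mu\tau$, with $\mu\in X_*(T)$ and $\tau\in T(\WW)$. So $Y_{x,r}$ is a disjoint union of copies of $S$. Each copy maps to $[V_{x,r}/L_x]$ through the $\kappa$-point given by the coefficient of $t^r$ in $\gamma$. Hence $\Phi_{x,r}(F)$ is constant.

\emph{Step 2: raising the level.} Suppose that $G$ is not a torus. We have $\g=\mathfrak z\oplus\g_{\rm der}$. Subtracting the central component of $\gamma$ does not change $Y_{x,r}$, and it translates $F$ by a $\kappa$-point of the center. So we may assume that $\gamma\in\g_{\rm der}$.

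The roots span $\ft_{\rm der}^*$. Hence $\gamma$ is steady of level $d=\min_\alpha n_\alpha/m\ge r$, and its coefficient of $t^d$ is a non-central element $z\in\ft(\kappa)$. By \ref{depth}, the image of $Y_{x,s}$ in $V_{x,s}$ is nilpotent for $s<d$, and lies in $\chi^{-1}(\chi(z))$ for $s=d$. So Proposition \ref{raise} reduces us to the case $r=d$. By Lemma \ref{cochar}(a), we may then assume that $F$ is the $*$-extension of an object on a single orbit $L_xv$ with $\chi(v)=\chi(z)$.

Let $M\supset T$ be the proper Levi subgroup over $\WW$ whose roots are those with $d\alpha(z)=0$. It is $\theta$-stable. Since $p\nmid|W|$, we have $Z_G(z)=M_\kappa$, and the stabilizer of $z$ in $W$ is $W_M$. The element $\gamma$ is steady of level $d$ for $M$. All choices of $A$ are conjugate under $G^\theta(\WW)$. So we may assume that $A$ contains a maximal torus of $(M^\theta)^0$, whose apartment we denote by $\cA_M\subset\cA$.

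\emph{Step 3: we may assume that $x\in\cA_M$ and that $v$ has semisimple part $z$.} The group $\Delta_x$ acts on $v$ by a character of order dividing $m$. The kernel $\Delta'$ of this character fixes the semisimple part $v_s$, because $v\in\Lie(G^{\Delta'})$. The quotient $\Delta_x/\Delta'$ is \'etale, so uniqueness of the Jordan decomposition gives $v_s\in V_{x,d}$.

We now work in the fiber at $\xi=0$, with the twisted groups over $\kappa((t))$ and their extended buildings. Lift $v_s$ to $\wt v_s\in\g_{x,d}$ by multiplying its component in $\g_a$ by $u^j$, and put $\wt z=t^dz$. Over an algebraic closure, $\wt v_s$ is conjugate to $t^dv_s$ and hence to $\wt z$. The centralizer of $\wt z$ is connected reductive. By Steinberg's vanishing theorem for $H^1$ \cite[\S8.6]{BS}, we get $\wt v_s=\Ad(g)\wt z$ for some $g\in\cL G(\kappa)$. Thus $\wt z\in\g_{y,d}$ for the point $y=g^{-1}x$ of the building.

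This forces $y$ to lie in the building of $M$; compare \cite[Lemma 2.3.3]{KM}. Indeed, over $\kappa((u))$ the Iwasawa decomposition gives $y=m_0n_0y_0$. Here $y_0$ is in the apartment of $T$, $m_0\in M$, and $n_0$ is in the unipotent radical of a parabolic subgroup with Levi subgroup $M$. We have $\Ad(n_0^{-1})\wt z\in\g_{y_0,d}$, and $d\alpha(z)\ne0$ for the roots of this radical. Induction on the height of roots shows that $n_0$ fixes $y_0$. So $y$ lies in the building of $M$ over $\kappa((u))$, and by tame descent over $\kappa((t))$.

Multiplying $g$ on the right by an element of $\cL M(\kappa)$, we may assume that $y\in\cA_M$. The group $G_x(\kappa)$ acts transitively on the apartments containing $x$. So $g=h\nu$, where $h\in G_x(\kappa)$ and $\nu$ normalizes $A$. Modulo $G_{x,0+}$ we can write $\nu=u^\mu\nu_0$, with $\mu$ a cocharacter of $Z_G(A)$ and $\nu_0$ a $\kappa$-point of its normalizer. Fixed loci of automorphisms of order prime to $p$ on smooth $\WW$-schemes are smooth. So $\nu_0$ lifts to $\WW$ in such a way that $\nu$ extends to an element of $\cL G(S)$ normalizing $A$.

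Right translation by $\nu$ identifies $Y_{x,d}$ with $Y_{y,d}$, compatibly with an isomorphism $[V_{x,d}/L_x]\simeq[V_{y,d}/L_y]$ defined over $\kappa$. This isomorphism takes $\Ad(\bar h^{-1})v$ to an element with semisimple part $z$. Step 3 is proved.

\emph{Step 4: descent to $M$.} Now $v\in\fm_\kappa$. Consider the natural map
\begin{multline*}
\wt Y^M=\{g\in\cL M/M_{x,0+}\mid\Ad(g^{-1})\gamma\in v+\fm_{x,d+}\}\\
\longrightarrow\ \wt Y=\{g\in\cL G/G_{x,0+}\mid\Ad(g^{-1})\gamma\in v+\g_{x,d+}\}.
\end{multline*}
We claim that it is an isomorphism. It is injective because $\cL M\cap G_{x,0+}=M_{x,0+}$.

Let $g\in\cL G(R)$ represent a point of $\wt Y$, and put $X=\Ad(g^{-1})\gamma$. Let $\fm^\perp$ be the sum of the root spaces outside $\fm$. The operator $\operatorname{ad}(v)$ is homogeneous and is bijective on $\fm^\perp_\kappa$. By \eqref{comm} and successive approximation, we can multiply $g$ by an element of $G_{x,0+}(R)$ so that $X\in\cL\fm(R)$.

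It remains to check that $g\in\cL M(R)$. Since $R$ is reduced, we can do this at geometric points, and over an algebraic closure of the resulting valued field. There $X$ is conjugate under $M$ to $w\gamma$ for some $w\in W$. By \ref{depth} for $M$, the element $t^{-d}w\gamma$ reduces to a $W_M$-conjugate of $z$. Hence $wz=z$ and $w\in W_M$. As the centralizer of $\gamma$ is $T$, we get $g\in M$. This proves the claim.

Let $L'\subset L_x$ be the reductive quotient of $M_x$. It is the identity component of $L_x\cap M$. Since $Z_{L_x}(v)\subset Z_G(z)=M$, the subgroup $Z_{L'}(v)$ has finite index in $Z_{L_x}(v)$. The part of $Y_{x,d}$ lying over $L_xv$ is $\wt Y/Z_{L_x}(v)$. The corresponding space for $M$ and the orbit $L'v$ is $\wt Y^M/Z_{L'}(v)$, which is a finite \'etale cover of it.

So $\Phi_{x,d}(F)$ is a retract of $\Phi^M_{x,d}(F^M)$, where $F^M$ is the $*$-extension of the pullback of $F$ to $[L'v/L']$. The complex $\Phi^M_{x,d}(F^M)$ is constant by induction.
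\end{proof}

\section{The main theorems}\label{s:main}

\begin{proof}[Proof of Theorem \ref{A}]
We have $\Gamma_{r'+}\Gamma_{r+}=\Gamma_{r'+}$ for $r\le r'$, and $(0,r]$ contains finitely many critical heights. So Lemma \ref{between} and Proposition \ref{cross} show that
\begin{equation}\label{eq}
\Gamma_{r+}\colon\cU=\cC_{0+}\longrightarrow\cC_{r+}\quad\text{is an equivalence.}
\end{equation}
Since $\iota_*$ is fully faithful, this proves the first half of (a). Together with Proposition \ref{descent}, it gives the existence, uniqueness and functoriality of $\cK^0$.

For the second half of (a), let $\cK=\Ind_{x,0}(F)$ be a generator of $\cU$, and let $\cK'\in\cU$. Let $\cF$ be the pullback of $F$ to $\g_{x,0}$. Let $Z_r$ and $Z_\infty$ be the preimages in $\g_{x,0}$ of $\fX_{r+}$ and $\fN$. By base change and adjunction,
\[
\Hom_{\fX_{r+}}(\cK,\cK')=\Hom_{[Z_r/G_x]}(\cF,p_x^!\cK'),
\]
and the same holds for $\fN$ and $Z_\infty$.

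By \eqref{eq} and \ref{equiv}, the transition maps between the complexes $\Hom_{Z_r}(\cF,p_x^!\cK')$ are isomorphisms. Since $Z_\infty=\lim Z_r$ and $\cF$ is compact, their colimit is $\Hom_{Z_\infty}(\cF,p_x^!\cK')$. Applying \ref{equiv} once more gives $\Hom(\cK,\cK')\simeq\Hom_\fN(\cK,\cK')$.

Finally, in (b) we have $\cK|_\fN\simeq\cK^0|_\fN$. By (a), this determines $\cK^0$.
\end{proof}

\begin{para}{\bf The germ expansion on stalks.}
There are finitely many parahoric subgroups up to conjugacy. The nilpotent cone of each reductive quotient carries finitely many simple equivariant perverse sheaves. Let $\fS$ be the direct sum of the sheaves on $\fX$ induced from them. Then $\fS$ generates $\cU$. So $\cU$ is the category of perfect right modules over the dg algebra $\cH=\End(\fS)$.

For $\GL_n$, each of these perverse sheaves is a summand of a finite Springer sheaf. In this case we take $\fS=\cS_{\rm tn}$ instead.
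\end{para}

\begin{corollary}\label{germs}
Assume that $p$ is very good for $G$, or that $G=\GL_n$.
\begin{mylist}
\item For $r\ge0$ and $\cK\in\cD_{\le r}$, the $\cH$-module $N_\cK=\Hom_\fN(\fS,\cK)$ is perfect. For all $\gamma$ of depth greater than $r$ we have
\[
\cK_\gamma\simeq N_\cK\otimes^{\mathbb L}_\cH\fS_\gamma .
\]
\item There is an autoequivalence $\nabla$ of $\cU$ such that $(\nabla\cK)_\gamma\simeq\cK_{\varpi\gamma}$ for all topologically nilpotent $\gamma$. In particular, for $\GL_n$ there is an invertible $\cH$-bimodule $N$ such that
\[
C_*(\Fl_{\varpi\gamma})\simeq N\otimes^{\mathbb L}_\cH C_*(\Fl_\gamma)
\]
for all such $\gamma$, where $C_*$ is the complex which computes homology.
\end{mylist}
\end{corollary}

\begin{proof}
By Theorem \ref{A}, $N_\cK=\Hom(\fS,\cK^0)$ and $\cK^0\simeq N_\cK\otimes^{\mathbb L}_\cH\fS$. Taking stalks gives (a).

Pullback along multiplication by $\varpi$ is an equivalence $\cC_{1+}\to\cC_{0+}$. Let $\nabla$ be its composition with \eqref{eq} for $r=1$. For $\GL_n$, take $N=\Hom(\fS,\nabla\fS)$.
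\end{proof}

In (a), the module $N_\cK$ plays the role of the nilpotent orbital integrals of a test function, and $\fS_\gamma$ plays the role of the Shalika germs.

\begin{proof}[Proof of Theorem \ref{B}(a)]
We may assume that $W\ne1$. Then $p$ is odd and $m=2|W|$ is prime to $p$. Let $\dot w\in G(\WW)$ be a Tits lift of $w$. Then $\dot w^m=1$, so $\dot w=\mu(\zeta)$ for a cocharacter $\mu$ of $G$. Put $\theta=\Ad(\dot w)$. Over either base, conjugation by $\mu(u)$ identifies the $\theta$-twisted loop group with the untwisted one, and it embeds $\ft_w$ in the loop Lie algebra. Central components do not affect affine Springer fibers, so we discard them.

\emph{An interpolating family.} Let $n_\alpha/m$ be the valuation of $d\alpha(\gamma)$, and let $c_\alpha$ be its leading coefficient. For $j\ge0$, let $\ft^j\subset\ft_{\rm der}$ be the common kernel of the $d\alpha$ with $n_\alpha>j$. Since $p$ is very good, every set of roots spans a direct summand of $\ft_{\rm der}^*$. So the formation of $\ft^j$ commutes with base change.

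Let $B$ be $\cO[\varpi^{1/m}]$ or $\kappa[[u]]$. Expanding in powers of $u$, we see that $X\in\ft_{\rm der}\otimes B$ satisfies $d\alpha(X)\in u^{n_\alpha}B$ for all $\alpha$ if and only if $X\in\sum_ju^j\ft^j\otimes B$. Both rings $B$ are quotients of $\cO[[u]]$. Hence $\gamma$ lifts to an element
\[
\wt\gamma\in\sum_ju^j\ft^j\otimes\cO[[u]].
\]
By averaging over $\ZZ/m$ we can arrange that $\sigma\wt\gamma=w\wt\gamma$. The reduction of $\wt\gamma$ modulo $\varpi$ matches $\gamma$. Any matching $\gamma^\flat$ has a lift $\wt\gamma^\flat$ of the same kind. Put
\[
\gamma_S=[\xi]\,\wt\gamma+(1-[\xi])\,\wt\gamma^\flat\in\cL\ft(S).
\]
Its fibers at $\xi=1$ and $\xi=0$ are $\gamma$ and $\gamma^\flat$. We have $d\alpha(\gamma_S)\in u^{n_\alpha}([c_\alpha]+u\BB)$, so $\gamma_S$ is steady of level $0$.

\emph{Comparison.} Take $x$ in an alcove. Then $Y=Y_{x,0}$ is the family of affine Springer fibers of $\gamma_S$. By Theorem \ref{steady}, the complex $\sC(Y,\omega)$ is constant. This gives the isomorphism.

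By \ref{const}(a), it remains to see that generators of the two groups act on $\sC(Y,\omega)$ itself. For a parahoric subgroup $G_y\supset G_x$, the map $Y\to Y_{y,0}$ is a base change of the Grothendieck--Springer map of $L_y$. So the Weyl group of $L_y$ acts on $\sC(Y,\omega)$. The stabilizer of the alcove in $\wt W$ acts on $Y$ by right translations. On each fiber these operators generate Lusztig's action \cite{Lu}. The component group of $\cL T$ acts by left translation, through the sections $u^\mu\tau$ from Step 1 of the proof of Theorem \ref{steady}.
\end{proof}

\appendix
\section{The general linear group in every residue characteristic}\label{s:wild}

We prove Theorem \ref{B}(b), using Bando's line with $m=1$. Levi subgroups no longer suffice for the induction. We replace them by the steps in the resolution of the curve $\Spec\cO[\gamma]$.

\begin{para}\label{tree}{\bf The resolution tree.}
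Write $K[\gamma]=\prod_iE_i$ as a product of fields, with normalized valuations $\ord_i$. A \emph{node} consists of a set $I$ of indices and elements $f,g\in\prod_{i\in I}\cO_{E_i}$ with $0<\ord_if<\infty$. Its \emph{rank} is $\sum_{i\in I}\ord_if$, and its \emph{slope} is $d=\min_{i}(\ord_ig/\ord_if)$. The root of the tree is $(f,g)=(\varpi,\gamma)$, with all the indices. It has rank $n$.

Nodes of rank one are leaves. At any other node, write $d=a/b$ in lowest terms, put $h=g^b/f^a$, and let $c_i\in\kappa$ be the residue of $h$ in $E_i$.
\begin{mylist}
\item If the $c_i$ are not all equal, we \emph{split} $I$ into the subsets $I_c=\{i\mid c_i=c\}$ and keep $f$ and $g$. The new nodes have slope at least $d$.
\item If all $c_i$ equal $c$, then $c\ne0$. Choose integers $k,l$ with $kb+la=1$, taking $(k,l)=(1,0)$ if $b=1$. We \emph{substitute} $f'=f^kg^l$ and $g'=h-[c]$. This divides the rank by $b$, and
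\begin{equation}\label{subst}
f=f'^{\,b}([c]+g')^{-l},\qquad g=f'^{\,a}([c]+g')^{k}.
\end{equation}
\end{mylist}
\end{para}

\begin{lemma}
The slope is finite at every node which is not a leaf, and the tree is finite.
\end{lemma}

\begin{proof}
Let $\cO_{f,g}$ be the closed $\cO$-subalgebra generated by $f$ and $g$. By \eqref{subst} and induction, it contains $\varpi/f$ and spans $\prod_{i\in I}E_i$ over $K$.

Along an infinite branch the rank is eventually constant. From then on every step is a substitution with $b=1$, so $g=\sum_j[c_j]f^{a_j}$ with increasing exponents $a_j$. In this case, and also if $g=0$, the ring $\cO_{f,g}$ is a quotient of $\cO[[f]]$ in which $f$ divides $\varpi$. It is then a discrete valuation ring with uniformizer $f$ and fraction field $\prod_{i\in I}E_i$. So the rank is one and the node is a leaf. This proves both assertions.
\end{proof}

\begin{para}{\bf The degeneration.}
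At the leaf with index $i$, the element $f$ is a uniformizer of $E_i$, and $g=\sum_j[c_j]f^j$. Lift them to $\tau$ and $\sum_j[c_j]\tau^j$ in $\cO[[\tau]]$. Going back through \eqref{subst}, we obtain lifts of $f$ and $g$ to $\prod_{i\in I}\cO[[\tau]]$ at every node. From now on $f$, $g$ and $h$ denote these lifts.

Each nonzero component of $f$ or $g$ is a unit times a power of $\tau$, with the same order as before. The formulas of \ref{tree} still hold, and $h$ has the same residues $c_i$. Let $(t,\gamma_S)$ be the lifted pair at the root. By \eqref{subst}, we have $t/f\in\cO_{f,g}$ at every node. Put
\[
B_i(R)=W_\cO(R)[[\tau]]/(\varpi-[\xi]\,t_i(\tau)).
\]
This is a free $\BB(R)$-module of rank $[E_i:K]$. So multiplication by $\gamma_S$ on $\prod_iB_i$ is an element of $\mathfrak{gl}_n(\BB(S))$.

At $\xi=1$ we have $B_i=\cO_{E_i}$, and we recover $\gamma$ up to conjugacy. At $\xi=0$ we have $B_i=\kappa[[\tau]]$, and we obtain an element $\gamma^\flat\in\mathfrak{gl}_n(\kappa[[t]])$. Follow the tree from the root. The algebra $\kappa((t))[\gamma^\flat]$ contains all the successive $f$, $g$ and $h$, as well as the idempotents of the splittings. So it equals $\prod_i\kappa((\tau))$, and the characteristic polynomial of $\gamma^\flat$ is squarefree.
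\end{para}

\begin{para}{\bf Lattice chains.}
Fix a node of rank $n'$ and slope $d$. We use the notation of \ref{MP} for $\GL_{n'}$. Thus $x\in\RR^{n'}$ gives an $\RR/\ZZ$-grading of $\kappa^{n'}$, and $V_{x,s}$ is its space of endomorphisms of degree $s$.

For $0\le s\le d$, let $Y_{x,s}(R)$ be the set of decreasing, left continuous families $(N_\beta)_{\beta\in\RR}$ of $\BB(R)$-lattices in $\prod_{i\in I}B_i(R)[1/t]$ such that
\[
fN_\beta=N_{\beta+1},\qquad gN_\beta\subset N_{\beta+s},
\]
and such that $N_\beta/N_{\beta+}$ is a projective $R$-module of rank $\#\{j\mid x_j\equiv\beta\bmod\ZZ\}$. The lattices are stable under $\cO_{f,g}$, so $tN_\beta\subset N_{\beta+1}$. The space $Y_{x,s}$ is closed in a finite product of affine Grassmannians over $S$.

The action of $g$ on $\bigoplus_{\beta\in\RR/\ZZ}N_\beta/N_{\beta+}$, where we identify $N_\beta$ with $N_{\beta+1}$ by $f$, defines a map $Y_{x,s}\to[V_{x,s}/L_x]$. Put $\Phi_{x,s}(F)=\sC(Y_{x,s},F)$.

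These functors satisfy the two conditions of Proposition \ref{raise}. For (a), refining a chain is the same as choosing a flag in its graded quotients, because $t$ acts by zero on them. For (b), if $s<d$, then $g^jN_\beta\subset N_{(\beta+js)+}$ for large $j$, so $g$ acts nilpotently on the graded quotients.
\end{para}

\begin{proposition}\label{wild}
At every node, $\Phi_{x,s}(F)$ is constant for all $x$, all $0\le s\le d$ and all $F\in\cD_c([V_{x,s}/L_x])$.
\end{proposition}

\begin{proof}
We use induction, starting from the leaves. At a leaf $f=\tau$, so the lattices are the $\tau^jB_i$. Hence $Y_{x,s}$ is a disjoint union of copies of $S$. Each copy maps to $[V_{x,s}/L_x]$ through a $\kappa$-point, given by the coefficient of $\tau^s$ in $g$. So $\Phi_{x,s}(F)$ is constant.

At any other node, Proposition \ref{raise} reduces us to the case $s=d$. Then every $N_\beta$ is stable under $h$.

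\emph{Splitting.} The idempotents of the subsets $I_c$ lie in the closure of $\cO[h]$, so they split every chain. Thus $Y_{x,d}$ is a finite disjoint union of fiber products over $S$ of spaces $Y_{x_c,d}$ attached to the nodes $I_c$. On such a product, the map to $[V_{x,d}/L_x]$ factors through the direct sum map from $\prod_c[V^c/L_{x_c}]$. Here $V^c\subset V_{x_c,d}$ is the locus where $v^b-c$ is nilpotent.

By Lemma \ref{cochar}(a), each $V^c$ has finitely many orbits. Their stabilizers are unit groups of algebras, hence connected. So $\cD_c(\prod_c[V^c/L_{x_c}])$ is generated by external products. The K\"unneth formula and the induction hypothesis finish this case.

\emph{Substitution.} Now $h$ is invertible in $\cO[[g']]$, so $hN_\beta=N_\beta$. From $g^b=f^ah$ we get $gN_\beta=N_{\beta+d}$. Hence $f'N_\beta=N_{\beta+1/b}$ and $g'N_\beta\subset N_\beta$. Thus $N'_\beta=N_{\beta/b}$ is a chain for the node $(f',g')$ with $s=0$. By \eqref{subst}, this construction can be reversed. So $Y_{x,d}$ is either empty or isomorphic to a space $Y_{x',0}$ for the new node.

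The element $g'$ acts nilpotently on the graded quotients. Applied to them, the formulas \eqref{subst} define a morphism $[\cN'/L_{x'}]\to[V_{x,d}/L_x]$ over $\kappa$, where $\cN'\subset V_{x',0}$ is the nilpotent cone. The structure map of $Y_{x,d}$ factors through this morphism. So $\Phi_{x,d}(F)\simeq\Phi_{x',0}(F')$, where $F'$ is the pullback of $F$, extended from $\cN'$ to $V_{x',0}$. This complex is constant by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(b)]
At the root, take $s=0$ and let $x$ lie in an alcove. Then $Y_{x,0}$ is the family of affine Springer fibers of $\gamma_S$. By Proposition \ref{wild}, the complex $\sC(Y_{x,0},\omega)$ is constant. Its fibers at $\xi=1$ and $\xi=0$ compute $H_*(\Fl_\gamma)$ and $H_*(\Fl_{\gamma^\flat})$. Compatibility with $\wt W$ follows as in the proof of part (a).
\end{proof}

\begin{thebibliography}{BMRT}
\bibitem[Ba]{Ba} K. Bando, \emph{Derived Satake category and affine Hecke category in mixed characteristics}, preprint (2023).
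\bibitem[BI]{BI} S. Bartling and K. Ito, \emph{Close fields, affine Springer fibers and fundamental lemmas}, arXiv:2603.18574.
\bibitem[BMRT]{BMRT} M. Bate, B. Martin, G. R\"ohrle and R. Tange, \emph{Complete reducibility and separability}, Trans. Amer. Math. Soc. 362 (2010).
\bibitem[BC]{BC} R. Bezrukavnikov and C. Chan, \emph{Generic character sheaves on parahoric subgroups}, arXiv:2401.07189.
\bibitem[BS]{BS} A. Borel and T. A. Springer, \emph{Rationality properties of linear algebraic groups II}, T\^ohoku Math. J. 20 (1968).
\bibitem[BKV]{BKV} A. Bouthier, D. Kazhdan and Y. Varshavsky, \emph{Perverse sheaves on infinite-dimensional stacks, and affine Springer theory}, Adv. Math. 408 (2022).
\bibitem[Br]{Br} T. Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).
\bibitem[Chi]{Chi} J. Chi, \emph{Witt vector affine Springer fibers}, Compos. Math. 162 (2026).
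\bibitem[DeB]{DeB} S. DeBacker, \emph{Homogeneity results for invariant distributions of a reductive $p$-adic group}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002).
\bibitem[GKM]{GKM} M. Goresky, R. Kottwitz and R. MacPherson, \emph{Codimensions of root valuation strata}, Pure Appl. Math. Q. 5 (2009).
\bibitem[GKO]{GKO} E. Gorsky, O. Kivinen and A. Oblomkov, \emph{The affine Springer fiber--sheaf correspondence}, Adv. Math. 464 (2025).
\bibitem[HHZ]{HHZ} X. He, A. Heleodoro and X. Zhu, \emph{Tame character sheaves and Newton stratification on loop groups}, arXiv:2612.31927.
\bibitem[Ho]{Ho} R. Howe, \emph{The Fourier transform and germs of characters}, Math. Ann. 208 (1974).
\bibitem[Ja]{Ja} J. C. Jantzen, \emph{Nilpotent orbits in representation theory}, in: Lie Theory, Progr. Math. 228, Birkh\"auser, 2004.
\bibitem[KP]{KP} T. Kaletha and G. Prasad, \emph{Bruhat--Tits theory: a new approach}, Cambridge University Press, 2023.
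\bibitem[KM]{KM} J.-L. Kim and F. Murnaghan, \emph{Character expansions and unrefined minimal $K$-types}, Amer. J. Math. 125 (2003).
\bibitem[KT]{KT} O. Kivinen and C.-C. Tsai, \emph{Shalika germs for tamely ramified elements in $GL_n$}, arXiv:2209.02509.
\bibitem[Lu]{Lu} G. Lusztig, \emph{Affine Weyl groups and conjugacy classes in Weyl groups}, Transform. Groups 1 (1996).
\bibitem[LY]{LY} G. Lusztig and Z. Yun, \emph{$\mathbf Z/m$-graded Lie algebras and perverse sheaves, I}, Represent. Theory 21 (2017).
\bibitem[NY]{NY} B. C. Ng\^o and Z. Yun, \emph{Character sheaves on loop Lie algebras: polar partition}, arXiv:2506.14584.
\bibitem[NV]{NV} N. Nissan and Y. Varshavsky, \emph{Witt affine Springer theory}, arXiv:2601.09798.
\bibitem[SGA3]{SGA3} M. Demazure and A. Grothendieck, \emph{Sch\'emas en groupes II}, Lecture Notes in Math. 152, Springer, 1970.
\bibitem[Sh]{Sh} J. Shalika, \emph{A theorem on semi-simple $p$-adic groups}, Ann. of Math. 95 (1972).
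\bibitem[Ts]{Ts} C.-C. Tsai, \emph{Inductive structure of Shalika germs and affine Springer fibers}, arXiv:1512.00445.
\bibitem[Wa1]{Wa1} J.-L. Waldspurger, \emph{Homog\'en\'eit\'e de certaines distributions sur les groupes $p$-adiques}, Publ. Math. IH\'ES 81 (1995).
\bibitem[Wa2]{Wa2} J.-L. Waldspurger, \emph{Endoscopie et changement de caract\'eristique}, J. Inst. Math. Jussieu 5 (2006).
\bibitem[We]{We} B. Webster, \emph{Coherent sheaves and quantum Coulomb branches I: tilting bundles from integrable systems}, arXiv:1905.04623.
\bibitem[Ya]{Ya} D. Yang, \emph{Categorical Moy--Prasad theory}, arXiv:2104.12917.
\bibitem[Yun]{Yun} Z. Yun, \emph{The spherical part of the local and global Springer actions}, Math. Ann. 359 (2014).
\bibitem[Zh]{Zh} X. Zhu, \emph{Affine Grassmannians and the geometric Satake in mixed characteristic}, Ann. of Math. 185 (2017).
\end{thebibliography}

\end{document}
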